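\documentclass{amsart}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\bs}{\backslash}

\begin{document}

\title[Level--rank duality for metaplectic theta functions]{Level--rank duality for metaplectic theta functions and the Bump--Hoffstein conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

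\begin{abstract}
Let $\Theta_k$ be the theta representation of Savin's cover of $\GL(k)$ over a global field, and suppose that the cover has degree $m$ on the special linear group. For $2\leq k\leq m-2$, the Hecke operators do not determine the Whittaker coefficients of $\Theta_k$. We prove that these coefficients are the complex conjugates of those of $\Theta_{m-k}$, after transposing Young diagrams and multiplying by Gauss sums indexed by hook lengths. As a main corollary, we prove the conjecture of Bump and Hoffstein for these covers, in all ranks and degrees: the Rankin--Selberg convolution of an automorphic form with a theta function is a Whittaker coefficient of an Eisenstein series.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

The Whittaker function of an automorphic form on $\GL(k)$ is a product of local functions, because local Whittaker models are unique. On a covering group uniqueness fails, and two questions arise. The local one asks for the dimension of the space of Whittaker functionals. The global one asks which functional is given by the Fourier coefficient of an automorphic form.

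The local question is now well understood for the tame covers of Kazhdan--Patterson and Savin (\emph{cf.} \cite{GGK}, \cite{Zou}). Much less is known about the global one, even for theta functions. On a cover of degree $m$, the theta representation $\Theta_k$ of $\GL(k)$ has Whittaker dimension $\binom mk$ at almost every place, in the normalization used below. This number is unchanged by $k\mapsto m-k$. Bump and Hoffstein \cite{BH89} made a conjecture which requires a global relation between the two ranks. It says that the convolution of a form on $\GL(r)$ with a theta function on $\GL(k)$ is a Whittaker coefficient of an Eisenstein series on $\GL(r+m-k)$, induced from that form and a theta function on $\GL(m-k)$.

The previous results are as follows.
\begin{itemize}
\item Kazhdan and Patterson \cite{KP} determined the coefficients of $\Theta_k$ for $k=m$ and $k=m-1$, extending Patterson's work on the cubic theta function \cite{Pat}. For $2\leq k\leq m-2$, the Hecke relations leave most coefficients undetermined. The first such case, $(m,k)=(4,2)$, is studied in \cite{EP}.
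\item For $k=m$ the conjecture is an identity between Euler products, so it is a local statement. It is known for Kazhdan--Patterson covers through the work of Bump--Hoffstein, Suzuki, Bump--Friedberg and Ginzburg (\cite{BH87}, \cite{Suz91}, \cite{BF}, \cite{Gin}).
\item Suzuki \cite{Suz97} and Gao \cite{Gao18} studied generalizations in which one of the representations has a unique Whittaker model.
\end{itemize}
For $2\leq k\leq m-2$, both sides of the conjecture contain undetermined coefficients, and no local computation can prove it. To our knowledge it was open in this range.

\subsection{Main theorem and applications}

Let $F$ be a global field containing the $n$-th roots of unity, where $n\geq3$, and put $m=n/\gcd(n,2)$. We use Savin's $n$-fold cover of $\GL(k)$, whose restriction to $\mathrm{SL}(k)$ is Matsumoto's $m$-fold cover. Fix a finite set $S$ containing the bad places.

Let $\theta$ be an automorphic form which is spherical outside $S$. For a family $\bl=(\lambda_v)_{v\notin S}$ of dominant weights, almost all zero, let $\tau_\theta(\bl)$ be the normalized value of its Whittaker function at $\prod_v\varpi_v^{\lambda_v}$.

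Write $m=j+k$. Let $\Pa(k,j)$ be the set of partitions with at most $k$ rows and $j$ columns. For $\lambda\in\Pa(k,j)$ with transpose $\lambda^t$, put
$$\lambda^*=(-\lambda^t_j,\dots,-\lambda^t_1),\qquad \g_v(\lambda)=\prod_{b\in\lambda}\g_v(h(b)).$$
Here $h(b)$ is the hook length of the box $b$, and $\g_v(d)$ is the normalized Gauss sum of the $d$-th power of the $m$-th power residue character (\emph{cf.} \S\ref{ssCS}). The Hecke relations express every coefficient of $\Theta_k$ through those with all $\lambda_v\in\Pa(k,j)$.

\begin{theorem}[\emph{cf.} Theorem \ref{thmmain}]\label{thmintro}
Let $1\leq k\leq m-1$. For every $\theta\in\Theta_k$ spherical outside $S$, there is $\theta'\in\Theta_{m-k}$ spherical outside $S$ such that
$$\tau_\theta(\bl)=\prod_{v\notin S}\g_v(\lambda_v)\cdot\ol{\tau_{\theta'}(\bl^*)}$$
for all families $\bl$ with $\lambda_v\in\Pa(k,m-k)$.
\end{theorem}

We call this level--rank duality, after the duality of conformal field theory in which diagrams are transposed in the same way. Its main consequence is the Bump--Hoffstein conjecture for these covers, in the following adelic form.

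\begin{corollary}[\emph{cf.} Theorem \ref{thmBH}]
Let $\varphi$ be a vector, spherical outside $S$, in an irreducible automorphic representation $\sigma$ of the opposite cover of $\GL(r)$, for any $r\geq1$. Then
$$\sum_{\bl}\tau_\varphi(\bl)\tau_\theta(\bl)\,\|\bl\|^{-s}=L^S\big(ms-\tfrac{k-1}2,\sigma\times\Theta_1\big)\,W_E(s),$$
where $W_E(s)$ is the Whittaker coefficient of an Eisenstein series on $\GL(r+m-k)$ induced from $\ol{\theta'}\otimes\varphi|\det|^{s-1/2}$.
\end{corollary}

Three special cases of Theorem \ref{thmintro} deserve mention.
\begin{itemize}
\item For $k=m-1$ the dual group is $\GL(1)$. We recover the fact that the coefficients are products of Gauss sums.
\item For $k=2$, the coefficients of the classical theta function of order $m$ determine all the coefficients on $\GL(m-2)$, and conversely.
\item For $m=2k$, the coefficients of $\Theta_k$ are related to their own complex conjugates.
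\end{itemize}

\subsection{Sketch of proof}

Both $\Theta_j$ and $\Theta_k$ occur in a constant term of $\Theta_m$. We study the Rankin--Selberg integral of $\Theta_m$ against $\ol{\Theta}_j$ on $\GL(m)\times\GL(j)$, in three steps.
\begin{enumerate}
\item By the case $k=m$ of the conjecture, the unfolded integral is a combination of Whittaker coefficients of $\ol\Theta_j$. We reprove this case in Section \ref{secspherical}.
\item As the determinant tends to $0$, the leading term of the integral is a Petersson product on $\Theta_j$ times a Whittaker coefficient of $\Theta_k$. This is proved in Section \ref{secglobal}.
\item Locally, the zeta integral and the constant term are related by a linear map $D$ between Whittaker spaces. In Sections \ref{seczeta} and \ref{seclocal} we show that $D$ satisfies the local form of the conjecture, and we deduce its explicit expression.
\end{enumerate}
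The local tools are those of \cite{BZ} and \cite{JPSS}, together with root exchange \cite{GRS}.

We use Savin's cover because the blocks of its Levi subgroups commute, and we do not write out a version for Kazhdan--Patterson covers. The form $\theta'$ is not made explicit at the places in $S$. The theorem relates the undetermined coefficients to each other, but does not evaluate them.

\section{Notations}

Let $\A$ be the ring of adeles of $F$. Since $n\geq3$, the field $F$ has no real place. We fix a non-trivial character $\psi$ of $F\bs\A$ and a faithful character $\epsilon$ of $\mu_n$. A representation is \emph{genuine} if $\mu_n$ acts by $\epsilon$, and \emph{anti-genuine} if it acts by $\epsilon^{-1}$. Statements about the first kind apply to the second after inverting $\epsilon$ and $\psi$.

Put $G_a=\GL(a)$ and $\nu=|\det|$. Let $U_a$ be the upper unitriangular group, $\delta$ the modulus character of the upper Borel subgroup, and $\psi(u)=\psi(\sum u_{i,i+1})$. Unipotent groups carry self-dual measures, and maximal compact subgroups have volume $1$.

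For a decomposition into two blocks, $N$ is the upper unipotent radical and $P^-=MN^-$ is the lower parabolic subgroup. We write $\Sigma\times\pi$ for normalized induction from $P^-$, with $\Sigma$ on the upper left block.

Let $\pi$ be a smooth representation at a finite place. We denote by $\J(\pi)$ its space of $(U_a,\psi)$-coinvariants if it is genuine, and of $(U_a,\psi^{-1})$-coinvariants if it is anti-genuine. The class of $x\in\pi$ is $[x]$, and $W_x(g)=[gx]$ is a Whittaker function with values in $\J(\pi)$. Twisting by $\nu^s$ does not change $\J(\pi)$. The Jacquet integral
$$[f]=\int_N[f(u)]\,\psi^{-1}(u)\,du$$
identifies $\J(\Sigma\times\pi)$ with $\J(\Sigma)\otimes\J(\pi)$ (\emph{cf.} \cite{Banks}). It is transitive, and holomorphic in unramified twists.

\section{Savin's cover and theta representations}

\subsection{The cover}

Let $\ol G_a$ be the pull-back of Matsumoto's $n$-fold cover of $\mathrm{Sp}(2a)$ to the Siegel Levi subgroup (\emph{cf.} \cite{Kap}, \cite{Zou}). The diagonal blocks of a Levi subgroup commute in $\ol G_a$, and they are covers of the same kind. The cover splits over $G_a(F)$, canonically over unipotent subgroups, and over $K=G_a(\oo_v)$ for finite $v\nmid n$. We fix the standard splittings. The $m$-th powers are central in $\ol G_1$.

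\subsection{Theta representations}

Fix an irreducible genuine unitary automorphic representation $\rho$ of $\ol G_1(\A)$. Let $\Theta_a$ be the space of residues, at $s_i=(a+1-2i)/2m$, of the Eisenstein series induced from $\rho\nu^{s_1}\otimes\dots\otimes\rho\nu^{s_a}$. Thus $\Theta_1=\rho$. We use smooth vectors at the archimedean places.

Let $S$ be a non-empty finite set containing the archimedean places, those dividing $n$, and those where $\rho$ or $\psi$ is ramified. We need the following facts. They are proved in \cite[Chapters I and II]{KP}; for Savin's cover see \cite{Gao17} and \cite{Kap}.
\begin{enumerate}
\item[(T1)] $\Theta_a=\bigotimes_v\Theta_{a,v}$ is irreducible and square-integrable modulo the center. Its contragredient is its complex conjugate $\ol\Theta_a$.
\item[(T2)] For $a=j+k$, the normalized constant term along $N^-$ is a non-zero map
$$c:\Theta_a\longrightarrow\Theta_j\nu^{k/2m}\otimes\Theta_k\nu^{-j/2m}.$$
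At a finite place, the right-hand side is the normalized Jacquet module along $N^-$. The normalized Jacquet module along $U_a$ is $\rho\nu^{(1-a)/2m}\otimes\dots\otimes\rho\nu^{(a-1)/2m}$.
\item[(T3)] The space of (continuous) Whittaker functionals of $\Theta_{a,v}$ is finite-dimensional for all $v$. For $v\notin S$ it has dimension $\binom ma$, and $\Theta_{a,v}$ has a spherical vector $\theta_a^0$, unique up to a scalar.
\end{enumerate}
For $v\notin S$ we normalize the local map $c$ by $c(\theta_a^0)=\theta_j^0\otimes\theta_k^0$. We normalize the spherical vector $\bar\theta_a^0$ of the contragredient by $\langle\theta_a^0,\bar\theta_a^0\rangle=1$.

\section{Spherical Whittaker functions}\label{secspherical}

In this section we fix $v\notin S$ and drop it from the notation. Let $q$ be the cardinality of the residue field, and fix a lift to $\ol G_1$ of a uniformizer $\varpi$. Placing its powers in the diagonal blocks gives a homomorphism $y\mapsto\varpi^y$ from $\Z^a$ to $\ol G_a$. Put $|y|=\sum y_i$ and $z_i=\varpi^{m\varepsilon_i}$, where $(\varepsilon_i)$ is the standard basis.

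The Satake transform identifies the spherical Hecke algebra with $\C[z_1^{\pm1},\dots,z_a^{\pm1}]^{S_a}$. Let $\beta=\rho(\varpi^m)$. If $x\in\pi$ is an anti-genuine spherical Hecke eigenvector with Satake parameters $\alpha_i$, we put
$$L(s,\pi\times\rho)=\prod_i(1-\alpha_i\beta q^{-s})^{-1}.$$

\subsection{The Casselman--Shalika formula}\label{ssCS}

The \emph{shifted entries} of $y\in\Z^a$ are the numbers $a_i=y_i+1-i$. Their multiset of residues modulo $m$ is the \emph{type} of $y$. A right $K$-invariant Whittaker function $W$ is determined by the values $\wh W(\lambda)=\delta^{-1/2}(\varpi^\lambda)W(\varpi^\lambda)$ at dominant weights $\lambda$.

Let $f$ be the spherical vector of a principal series. The Jacquet integral expresses $\wh W_f(\lambda)$ as a finite combination of the vectors $\varpi^yf(1)$, with coefficients independent of the inducing data. We record it as a Laurent polynomial $w_\lambda$ in symbols $X^y$. It is supported on weights $y\leq\lambda$ in the dominance order, and its leading term is $X^\lambda$. So the $w_\lambda$ are linearly independent. Consequently, a finite linear relation among the values $\wh W(\lambda)$ holds for all $W$ if it holds for principal series.

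For $a=2$ and $d=y_1-y_2+1\geq1$, integration over the shells $|u|=q^l$ gives
\begin{equation}\label{eqrankone}
w_y=X^y+(1-q^{-1})\sum_{0<l<d,\ m\mid l}X^{y+(-l,l)}+q^{-1/2}\g(d)X^{y+(-d,d)},
\end{equation}
where $\g(d)=q^{-1/2}\sum_{u\in(\oo/\varpi)^\times}\chi(u)^d\psi(u/\varpi)$. The character $\chi$ has order $m$. It gives the action of $h(u\varpi^{-1})h(u)^{-1}h(\varpi^{-1})^{-1}\in\mu_n$, where $h$ is Steinberg's lift of the coroot. We reserve the notation $\g(d)$ for anti-genuine representations; for genuine ones $\chi$ is inverted.

The next proposition is a qualitative form of the known straightening rules (\cite{BBBG}, \cite{BP}).

\begin{proposition}\label{propCS}
The function $\wh W$ extends, linearly in $W$, to a function $y\mapsto W[y]$ on $\Z^a$ with the following properties.
\begin{enumerate}
\item A Hecke operator with Satake transform $\sum h_\mu z^\mu$ sends $W[y]$ to $\sum h_\mu W[y+m\mu]$.
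\item If $a_i\leq a_{i+1}$, then $W[y]$ is a linear combination of values $W[y']$, with $y'$ of the same type. Each $y'$ arises by replacing $(a_i,a_{i+1})$ with a strictly decreasing pair in $[a_i,a_{i+1}]$ having the same sum. The coefficients depend only on $y_i$ and $y_{i+1}$.
\item If $W=W_x$ with $x$ in an admissible representation, then $W[y]=\Lambda(\varpi^y\bar x)$. Here $\bar x$ is the image of $x$ in the normalized Jacquet module along $U_a$, and $\Lambda$ is linear.
\end{enumerate}
\end{proposition}

\begin{proof}
First let $W=W_x$ as in (3). The vectors fixed by the pro-$p$ Iwahori subgroup map isomorphically onto the corresponding invariants of the Jacquet module (\emph{cf.} \cite{GGK}). Let $\Lambda$ be the inverse map followed by $[\,\cdot\,]$. For dominant $y$, averaging $\varpi^yx$ over that subgroup is the same as averaging it over $U_a(\oo)$, which preserves its class. So (3) defines an extension of $\wh W$, and (1) follows from the definition of the Satake transform.

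To prove (2), consider the asymptotics of $W$ along the center of the Levi subgroup with one block of size $2$. They are given by a Whittaker function of the Jacquet module, so we may assume $a=2$. Applying (1) to $z_1+z_2$ repeatedly, we express $W[y]$ through dominant values, with universal coefficients. So we may assume that the representation is a principal series.

The sum in \eqref{eqrankone} is a geometric progression. For $d\leq0$ the extension is therefore given by the same formula, with the sum replaced by $-\sum_{d\leq l\leq0,\,m\mid l}X^{y+(-l,l)}$. This polynomial is supported on the segment from $y$ to $y+(-d,d)$, and its monomials have the type of $y$. Comparing leading terms gives (2).

Repeated use of (2) expresses every $W[y]$ through dominant values. This defines the extension for arbitrary $W$. Properties (1) and (2) persist, since they hold for principal series.
\end{proof}

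By (T2) and (3), translating $y$ by $m\Z^a$ multiplies $W_{\theta_a^0}[y]$ by a non-zero scalar. By (2), the space $\J(\Theta_a)$ is then spanned by the dominant values whose shifted entries lie in any given set of $m$ consecutive integers. By (T3) these form a basis. In particular, for $m=j+k$,
\begin{equation}\label{eqbases}
\big(\wh W_{\theta_k^0}(\lambda)\big)_{\lambda\in\Pa(k,j)}\quad\text{and}\quad\big(\wh W_{\bar\theta_j^0}(\lambda^*)\big)_{\lambda\in\Pa(k,j)}
\end{equation}
are bases of $\J(\Theta_k)$ and $\J(\ol\Theta_j)$, and $\J(\Theta_m)=\C[\theta_m^0]$.

\subsection{Two generating series}

Let $x\in\pi$ and $x'\in\pi'$ be spherical vectors of ranks $r$ and $r'$, one genuine and one anti-genuine. Put
$$Z(x,x';s)=\sum_\lambda\wh W_x(\lambda)\otimes\wh W_{x'}(\lambda)\,q^{-s|\lambda|},$$
where $\lambda$ ranges over partitions with at most $\min(r,r')$ rows.

For spherical vectors $e\in\Sigma$ and $x\in\pi$, let $f\in\Sigma\times\pi\nu^s$ be the spherical vector with $f(1)=e\otimes x$. Put $J(e,x;s)=[f]\in\J(\Sigma)\otimes\J(\pi)$.

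\begin{lemma}\label{lemstable}
If $\Sigma$ and $\pi$ are anti-genuine of ranks $j$ and $k$, with $j+k=m$, then
$$J(e,x;s-\tfrac12)=\sum_{\lambda\in\Pa(k,j)}\g(\lambda)\,\wh W_e(\lambda^*)\otimes\wh W_x(\lambda)\,q^{-s|\lambda|}.$$
\end{lemma}

\begin{proof}
This is essentially the stable case of \cite{BBF}. All the monomials of $w_\mu$ have the type of $\mu$, by \cite[Theorem I.4.2]{KP} or \cite{McN}. By transitivity, $w_\mu$ is for each $i$ a combination of the polynomials \eqref{eqrankone} in the positions $i,i+1$. Both end terms of \eqref{eqrankone} are non-zero, and they are exchanged by swapping the shifted entries. So the convex hull of the support of $w_\mu$ is stable under permutations of the shifted entries. It is therefore the convex hull of the orbit of $\mu$.

Suppose that the shifted entries of $\mu$ lie among $m$ consecutive integers. Then the support is the orbit itself, and only values $d<m$ occur. Hence swapping two adjacent shifted entries $a>b$ multiplies the coefficient by $q^{-1/2}\g(a-b)$.

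We apply this to $\mu=0$ in rank $m$, and to each of the two blocks. It shows that $J(e,x;0)$ is a sum over the weights in the orbit of $0$ that are dominant in each block, with the same coefficients as in $w_0$. These weights are the pairs $(\lambda^*,\lambda)$. The pairs of entries that have been swapped correspond to the boxes of $\lambda$, and their differences are the hook lengths.
\end{proof}

The following remark allows us to increase the rank of $\pi$.

\begin{lemma}\label{lemlimit}
Let $\pi$ have rank $r$, and let $x_1$ be the spherical vector of an irreducible representation $\pi_1$ of $\ol G_1$. Let $f_t\in\pi\times\pi_1\nu^t$ be spherical with $f_t(1)=x\otimes x_1$, and let $\lambda$ be a partition. As $t\to+\infty$, the value $\wh W_{f_t}(\lambda)$ tends to $\wh W_x(\lambda)\otimes[x_1]$ if $\lambda_{r+1}=0$, and to $0$ otherwise.
\end{lemma}

\begin{proof}
Write the argument of $f_t$ in the Jacquet integral as $\varpi^\lambda u$. The points $u\in N(\oo)$ contribute a constant multiple of $q^{-t\lambda_{r+1}}$, which is the stated limit if $\lambda_{r+1}=0$. The other points contribute higher powers of $q^{-t}$.
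\end{proof}

\subsection{The case $k=m$}

\begin{proposition}\label{propBHzero}
For every anti-genuine spherical Hecke eigenvector $x\in\pi$, we have
$$Z(x,\theta_m^0;s)=L\big(ms-\tfrac{m-1}2,\pi\times\rho\big)\,[x]\otimes[\theta_m^0].$$
\end{proposition}

\begin{proof}
By Lemma \ref{lemlimit} we may assume that $\pi$ has rank $r\geq m$. Define a $K$-invariant Whittaker function $V$ on $\ol G_r$ as follows. Put $\wh V(\lambda)=\wh W_{\theta_m^0}(\lambda)$ if $\lambda$ is a partition with at most $m$ rows, and $\wh V(\lambda)=0$ otherwise. Let $b=\beta q^{(m-1)/2}$. We claim that
\begin{equation}\label{eqperiod}
V[y]=b\,V[y-m\varepsilon_1]\qquad\text{if }y_1\geq1.
\end{equation}
By Proposition \ref{propCS}(2) we may assume $a_2>\dots>a_r$. Both $a_1$ and $a_1-m$ are at least $1-m$. So further straightening involves only the shifted entries that are at least $1-m$, and produces entries with the same bound. Hence both sides of \eqref{eqperiod} vanish unless the remaining entries are exactly $-m,\dots,1-r$.

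In that case the two values of $V$ are the corresponding values of $W_{\theta_m^0}[\,\cdot\,]$ in rank $m$. Since $z_1$ acts by $b$ on the Jacquet module of $\Theta_m$, Proposition \ref{propCS}(3) gives \eqref{eqperiod}.

Let $h$ be the Hecke operator with Satake transform $\prod_i(1-bz_i^{-1})$. For dominant $\lambda$,
$$\wh{hV}(\lambda)=\sum_{I\subset\{1,\dots,r\}}(-b)^{|I|}\,V\Big[\lambda-m\sum_{i\in I}\varepsilon_i\Big].$$
If $\lambda_1\geq1$, the terms cancel in pairs by \eqref{eqperiod}. If $\lambda_1\leq0$, only the term with $\lambda=0$ and $I=\emptyset$ survives, because $V[y]=0$ for $|y|<0$. So $\wh{hV}$ is supported at $0$, with value $[\theta_m^0]$.

Now pair $hV$ with $W_x\nu^s$ over $U_r\bs G_r$. The adjoint of $h$ acts on $W_x\nu^s$ by $\prod_i(1-b\alpha_iq^{-ms})$, and the result follows.
\end{proof}

\section{Main theorem}

Let $\theta$ be a genuine automorphic form on $\ol G_a(\A)$ fixed by $K^S=\prod_{v\notin S}G_a(\oo_v)$. For $t=\prod_{v\notin S}\varpi_v^{\lambda_v}$, put
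$$\tau_\theta(\bl)=\delta^{-1/2}(t)\int_{U_a(F)\bs U_a(\A)}\theta(ut)\,\psi^{-1}(u)\,du.$$
For anti-genuine forms we replace $\psi^{-1}$ by $\psi$, so that $\tau_{\bar\theta}=\ol{\tau_\theta}$. From now on $m=j+k$ with $j,k\geq1$.

\begin{theorem}\label{thmmain}
Consider functions on the set of families $\bl=(\lambda_v)_{v\notin S}$ with $\lambda_v\in\Pa(k,j)$, almost all zero. The functions
$$\bl\mapsto\tau_\theta(\bl),\qquad\theta\in\Theta_k^{K^S},$$
form the same finite-dimensional space as the functions
$$\bl\mapsto\prod_{v\notin S}\g_v(\lambda_v)\cdot\ol{\tau_{\theta'}(\bl^*)},\qquad\theta'\in\Theta_j^{K^S}.$$
\end{theorem}

This space is non-zero for large $S$, because $\Theta_k$ is globally generic for $k\leq m$ (\emph{cf.} \cite[\S II.2]{KP}).

\section{Zeta integrals and Jacquet modules}\label{seczeta}

We work again at a place $v\notin S$. All representations in this section have finite length, and their constituents occur in principal series. An \emph{exponent} is a real number $t$ such that the twist by $\nu^t$ of a unitary representation of $\ol G_1$ occurs in the cuspidal support. A pair of representations is \emph{positive} if the sum of any exponent of the first and any exponent of the second is positive.

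\subsection{Root exchange and the Kirillov subspace}

Embed $G_j$ and $G_r$ as the upper and lower blocks of $G_{j+r}$. Let $R^+\subset N$ be the subgroup supported in the columns $j+2,\dots,j+r$. Let $R^-\subset N^-$ be the subgroup supported in the rows $j+1,\dots,j+r-1$. Put $Y^\pm=U_r\ltimes R^\pm$, and extend $\psi$ from $U_r$ trivially on $R^\pm$.

For a genuine representation $\Xi$ of $\ol G_{j+r}$, let $\Xi^\pm$ be its $(Y^\pm,\psi)$-coinvariants. Root exchange (\cite[Lemma 2.6]{JPSS}, \cite{GRS}) gives mutually inverse isomorphisms
$$E:\Xi^-\to\Xi^+,\quad\xi\mapsto\int_{R^-}u\xi\,du,\qquad\qquad E^{-1}:\xi\mapsto\int_{R^+}u\xi\,du.$$
Both integrands are compactly supported, and $E(h\xi)=|\det h|^{1-r}hE(\xi)$ for $h\in\ol G_j$. If $\xi$ is spherical, the integrands are supported on the integral points.

The space $\Xi^+$ is a representation of the mirabolic subgroup of $\ol G_{j+1}$. It carries the Bernstein--Zelevinsky filtration (\cite[\S3]{BZ}; see \cite{GWZ} for covers). We call the smallest term $\Xi^0$ the \emph{Kirillov subspace}. It has two properties.
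\begin{itemize}
\item The map $\xi\mapsto W_\xi|_{\ol G_j}$ identifies $\Xi^0$ with the space of all smooth $\J(\Xi)$-valued Whittaker functions that are compactly supported modulo $U_j$.
\item For $1\leq i\leq j$, the space $\Xi^0$ has no coinvariants under the unipotent radical $N_i\subset G_{j+1}$ of type $(i,j+1-i)$.
\end{itemize}
The other graded pieces are induced from the derivatives of $\Xi$ on $\ol G_i$, for $1\leq i\leq j$.

Let $\Sigma'$ be an anti-genuine representation of $\ol G_j$. For $\xi\in\Xi^+$ and $e'\in\Sigma'$, put
$$\zeta(\xi,e')=\int_{U_j\bs G_j}W_\xi(h)\otimes W_{e'}(h)\,|\det h|^{-r/2}\,dh.$$

\begin{lemma}\label{lemkirillov}
If $(\Xi,\Sigma')$ is positive, then $\zeta$ converges absolutely. Every bilinear map $b$ on $\Xi^+\times\Sigma'$ satisfying $b(h\xi,he')=|\det h|^{r/2}b(\xi,e')$ equals $\Lambda\circ\zeta$ for a unique linear map $\Lambda$ on $\J(\Xi)\otimes\J(\Sigma')$.
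\end{lemma}

\begin{proof}
Convergence follows from the asymptotics of Whittaker functions. On $\Xi^0$, Frobenius reciprocity gives a unique $\Lambda$. If $b-\Lambda\circ\zeta$ were non-zero, it would induce a non-zero pairing on another graded piece. This gives an invariant pairing between normalized derivatives of $\Xi$ and $\Sigma'$ on some $\ol G_i$ with $i\geq1$. Their central exponents then add up to zero, contrary to positivity.
\end{proof}

\subsection{Induced representations}

Let $\Sigma$ be an irreducible genuine representation of $\ol G_j$ with $\J(\Sigma)\neq0$. Put $\Sigma'=\Sigma^\vee\nu$ and $\Xi=\Sigma\times\pi$, where $\pi$ has rank $r$.

\begin{proposition}\label{propA}
Assume that $(\Xi,\Sigma')$ is positive. There is a linear form $\kappa$ on $\J(\Sigma)\otimes\J(\Sigma')$ such that
$$(\kappa\otimes\id)\,\zeta(Ef,e')=[\langle f(1),e'\rangle]\in\J(\pi)\qquad(f\in\Xi,\ e'\in\Sigma').$$
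The form $\kappa$ is independent of $\pi$, and is unchanged when the roles of $\Sigma$ and $\Sigma'$ are exchanged.
\end{proposition}

\begin{proof}
We may assume $\J(\pi)\neq0$. The right-hand side factors through $\Xi^-$, and transforms under $h\in\ol G_j$ by $|\det h|^{1-r/2}$. Composing it with $E^{-1}$ gives a map
$$b(f,e')=\int_{R^+}[\langle f(u),e'\rangle]\,du$$
to which Lemma \ref{lemkirillov} applies. So $b=\Lambda\circ\zeta$, and it remains to compute $\Lambda$.

Let $f$ be supported on $P^-N$, with $f(u)=\phi(u)\,e\otimes x$ for $u\in N$ and a test function $\phi$. Integrating $\phi$ over $R^+$ gives a function of the column $j+1$. Let $\Phi$ be its Fourier transform, a function on $F^j$. The Jacquet integral gives
$$W_f(h)=|\det h|^{r/2}\,\Phi(\varepsilon_jh)\,W_e(h)\otimes[x].$$
Therefore $\zeta(f,e')=\zeta_0(e,e',\Phi)\otimes[x]$, where
$$\zeta_0(e,e',\Phi)=\int_{U_j\bs G_j}W_e(h)\otimes W_{e'}(h)\,\Phi(\varepsilon_jh)\,dh.$$
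On the other hand, $b(f,e')=(\int\Phi)\langle e,e'\rangle[x]$.

The vectors $\zeta_0(e,e',\Phi)$ span $\J(\Sigma)\otimes\J(\Sigma')$. To see this, take $\Phi$ supported near $\varepsilon_j$, and take $e$ such that the restriction of $W_e$ to the mirabolic subgroup is supported near $U_j$. It follows that $\Lambda=\kappa\otimes\id$, where $\kappa$ is characterized by
$$\kappa\big(\zeta_0(e,e',\Phi)\big)=\Big(\int\Phi\Big)\langle e,e'\rangle.$$
This condition does not involve $\pi$, and it is symmetric in $\Sigma$ and $\Sigma'$.
\end{proof}

\begin{proposition}\label{propB}
Let $\Xi'=\Sigma'\times\pi'$, where $\pi'$ has rank $r'<r$, and assume that $(\Xi,\Xi')$ is positive. Let $f\in\Xi$ and $f'\in\Xi'$ be spherical, with $f(1)=e\otimes x$, $f'(1)=e'\otimes x'$ and $\langle e,e'\rangle=1$. Then
$$(\kappa\otimes\id)\,Z(f,f';0)=Z(x,x';0).$$
\end{proposition}

\begin{proof}
We have
$$Z(f,f';0)=\int_{U_{j+r'}\bs G_{j+r'}}W_f(g)\otimes W_{f'}(g)\,|\det g|^{-(r-r')/2}\,dg.$$
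Replace $\Sigma'$ and $\pi'$ by $\Sigma'\nu^{s'}$ and $\pi'\nu^s$, with $\Re s'$ and $\Re(s-s')$ large. Insert the Jacquet integral for $W_{f'}$ and use the Iwasawa decomposition for $P^-\subset G_{j+r'}$. We get the integral over $h\in U_j\bs G_j$ and $g\in U_{r'}\bs G_{r'}$ of
$$\Big(\int_{N^-}W_f(u\,\mathrm{diag}(h,g,1))\,du\Big)\otimes W_{e'}(h)\otimes W_{x'}(g)\;|\det h|^{s'+r'-r/2}\,|\det g|^{s-(j+r-r')/2}.$$

Here $N^-\subset G_{j+r'}$ consists of the first $r'$ rows of $R^-$. Consider one of the other $r-1-r'$ rows, say row $b$, moved to the right of $\mathrm{diag}(h,g,1)$. The function $W_f$ vanishes unless this row is integral, by its right invariance under the integral root subgroups in column $b+1$. So integrating over these rows only multiplies the inner integral by $|\det h|^{1+r'-r}$. The inner integral thus equals $|\det h|^{-r'}W_{E(gf)}(h)$. Hence
\begin{equation}\label{equnfold}
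Z(f,f';0)=\int_{U_{r'}\bs G_{r'}}\zeta_{s'}(E(gf),e')\otimes W_{x'}(g)\,|\det g|^{s-(j+r-r')/2}\,dg,
\end{equation}
where $\zeta_{s'}$ is the zeta integral for $\Sigma'\nu^{s'}$.

By positivity, the left-hand side is holomorphic for $\Re s,\Re s'>-\varepsilon$, for some $\varepsilon>0$. On the right, only cosets $\varpi^\lambda K$ with $\lambda$ a partition contribute. So the coefficient of each power of $q^{-s}$ is a finite sum of zeta integrals, holomorphic for $\Re s'>-\varepsilon$. We may therefore put $s'=0$ in \eqref{equnfold}, viewed as a power series in $q^{-s}$.

By Proposition \ref{propA}, the form $\kappa$ sends $\zeta(E(gf),e')$ to $|\det g|^{j/2}W_x(g)$. The right-hand side becomes $Z(x,x';s)$, and we put $s=0$.
\end{proof}

\section{The local duality}\label{seclocal}

We stay at a place $v\notin S$, and identify $\J(\Theta_m)$ with $\C$ by means of $[\theta_m^0]$. Put
$$\Sigma_+=\Theta_j\nu^{k/2m},\qquad\Sigma_-=\ol\Theta_j\nu^{1-k/2m},\qquad\pi_+=\Theta_k\nu^{-j/2m}.$$
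Then $\Sigma_\mp=\Sigma_\pm^\vee\nu$. The exponents of $\Sigma_+\times\pi_+$ are at least $-\frac{m-1}{2m}$, and those of $\Sigma_-$ are at least $1-\frac{m-1}{2m}$. So this pair is positive.

By (T2) and Frobenius reciprocity, $\Theta_m$ embeds in $\Sigma_+\times\pi_+$, and evaluation at $1$ restricts to $c$. Let $\omega\in\J(\Theta_j)\otimes\J(\Theta_k)$ be the image of $[\theta_m^0]$. With $\kappa$ attached to $(\Sigma_+,\Sigma_-)$, we define
$$D:\J(\ol\Theta_j)\to\J(\Theta_k),\qquad D(x)=C\cdot(\kappa\otimes\id)(x\otimes\omega),\qquad C=\prod_{l=1}^j(1-q^{-l})^{-1}.$$

\begin{theorem}\label{thmlocal}
\begin{enumerate}
\item For $\xi\in\Theta_m$ and $e'\in\Sigma_-$, we have $D(\zeta(E\xi,e'))=C\,[\langle c(\xi),e'\rangle]$.
\item Let $x$ be the spherical vector of an anti-genuine representation $\pi$ of any rank $r$, which is irreducible or a principal series. Then
$$Z(\theta_k^0,x;s)=L\big(ms-\tfrac{k-1}2,\pi\times\rho\big)\,(D\otimes\id)\,J(\bar\theta_j^0,x;s-\tfrac12).$$
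\item For $\lambda\in\Pa(k,j)$, we have $\wh W_{\theta_k^0}(\lambda)=\g(\lambda)\,D\big(\wh W_{\bar\theta_j^0}(\lambda^*)\big)$. In particular, $D$ is bijective and $D[\bar\theta_j^0]=[\theta_k^0]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Statement (1) is Proposition \ref{propA} for $\Sigma_+\times\pi_+$, restricted to $\Theta_m$.

We prove (2), for any spherical Hecke eigenvector in a representation of the kind considered in Section \ref{seczeta}. By Lemma \ref{lemlimit} and the transitivity of Jacquet integrals, we may assume $r>k$. Let $\Re s$ be large, and apply Proposition \ref{propB} to
$$\Xi=\Sigma_-\times\pi\nu^{s+j/2m},\qquad\Xi'=\Sigma_+\times\pi_+.$$
The form $\kappa$ is the same as above, by its symmetry. The right-hand side of the proposition is $Z(\theta_k^0,x;s)$.

The spherical vector $f'$ of $\Xi'$ is the image of $\theta_m^0$. So Proposition \ref{propBHzero} gives
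$$Z(f,f';0)=L\big(-\tfrac{m-1}2,\Xi\times\rho\big)\,[f]\otimes\omega.$$
The $L$-factor is a product of two terms. The term from $\Sigma_-$ is $C$, and the term from $\pi$ is $L(ms-\frac{k-1}2,\pi\times\rho)$. The two twists in $\Xi$ differ by $s-\frac12$, so $[f]=J(\bar\theta_j^0,x;s-\frac12)$. This proves (2).

For (3), take for $\pi$ a principal series of rank $k$, and insert Lemma \ref{lemstable} into (2). By Proposition \ref{propCS}(1), multiplication by the $L$-factor turns $\wh W_x(\mu)$ into $\wh W_x(\mu)$ plus a series in the values $W_x[\mu+m\mu']$, with $0\neq\mu'\in\Z_{\geq0}^k$. Straightening writes these through dominant weights of the same type as $\mu$ and of larger size. An element of $\Pa(k,j)$ is determined by its type, so none of these weights lies in $\Pa(k,j)$.

The identity holds for all principal series. We may therefore compare the coefficients of $\wh W_x(\lambda)$ for $\lambda\in\Pa(k,j)$, and this gives the formula. Bijectivity follows from \eqref{eqbases}.
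\end{proof}

\section{The global duality}\label{secglobal}

\subsection{Reduction to a vanishing statement}

Let $\J^S(\Theta_k)$ be the restricted tensor product of the spaces $\J(\Theta_{k,v})$, $v\notin S$, with respect to the classes of the spherical vectors. Define $\J^S(\ol\Theta_j)$ in the same way. Then $D=\bigotimes_vD_v$ is an isomorphism between them.

For $\theta\in\Theta_k^{K^S}=\Theta_{k,S}$, the global Whittaker coefficient of $\theta\otimes(\cdot)$ defines a linear form $\ell_\theta$ on $\J^S(\Theta_k)$. We have
$$\tau_\theta(\bl)=\ell_\theta\Big(\bigotimes_v\wh W_{\theta_k^0}(\lambda_v)\Big).$$
By (T3), these forms make up a finite-dimensional space. The same holds for $\ol\Theta_j$.

\begin{proposition}\label{propvanish}
If $x\in\J^S(\ol\Theta_j)$ is annihilated by all $\ell_\vartheta$ with $\vartheta\in\ol\Theta_{j,S}$, then $Dx$ is annihilated by all $\ell_\theta$ with $\theta\in\Theta_{k,S}$.
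\end{proposition}

Granting this, finite-dimensionality shows that each $\ell_\theta\circ D$ equals some $\ell_\vartheta$. Exchanging $j$ and $k$ gives the opposite inequality of dimensions. Hence
\begin{equation}\label{eqdual}
\{\ell_\theta\circ D:\theta\in\Theta_{k,S}\}=\{\ell_\vartheta:\vartheta\in\ol\Theta_{j,S}\}.
\end{equation}
By Theorem \ref{thmlocal}(3), this is Theorem \ref{thmmain}.

\subsection{The leading term of a Rankin--Selberg integral}

For $\phi\in\Theta_m$ and $h\in\ol G_j(\A)$, put
$$\phi^\pm(h)=\int_{Y^\pm(F)\bs Y^\pm(\A)}\phi(uh)\,\psi^{-1}(u)\,du,$$
where $Y^\pm$ is defined with $r=k$. Let $\phi^c(h)$ be the same integral with $Y^-$ replaced by $U_k\ltimes N^-$. By (T2), the function $\phi^c$ lies in $\Theta_j\nu^{-k\eta}$, where $\eta=\frac12(1-\frac1m)$.

We use global root exchange, together with the Dixmier--Malliavin theorem at the archimedean places (\emph{cf.} \cite[\S7.1]{GRS}). For every $\xi_S\in\Theta_{m,S}$ it gives $\xi_S^\sharp\in\Theta_{m,S}$ such that, for all vectors $\xi^S$ outside $S$,
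\begin{equation}\label{eqexchange}
\phi^-(h)=|\det h|^{1-k}\,(\phi^\sharp)^+(h),\qquad\phi=\xi_S\otimes\xi^S,\quad\phi^\sharp=\xi_S^\sharp\otimes E\xi^S.
\end{equation}

Suppose that $E\xi^S$ lies in the Kirillov subspace at one finite place. Then $(\phi^\sharp)^+$, viewed as a function on the mirabolic subgroup of $\ol G_{j+1}(\A)$, has zero constant term along every $N_i$. So it has the usual Fourier expansion
\begin{equation}\label{eqfourier}
(\phi^\sharp)^+(h)=\sum_{\gamma\in U_j(F)\bs G_j(F)}W_{\phi^\sharp}(\gamma h),
\end{equation}
where $W_{\phi^\sharp}$ is the global Whittaker function.

If $F$ is a number field, let $\Gamma\subset\A^\times$ be the positive reals, embedded diagonally at the archimedean places. Otherwise let $\Gamma=\varpi_w^{2n\Z}$ for a place $w\in S$. We lift $\Gamma$ to the center of $\ol G_1(\A)$, and view $z\in\Gamma$ as a scalar in $\ol G_j(\A)$.

\begin{lemma}\label{lemasymp}
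Under the above assumption, for every $\vartheta\in\ol\Theta_j$ we have
$$\lim_{|z|\to0}|\det z|^{k\eta}\int_{G_j(F)\bs G_j(\A)^1}\phi^-(zh)\,\vartheta(zh)\,dh=\int_{G_j(F)\bs G_j(\A)^1}\phi^c(h)\,\vartheta(h)\,dh.$$
\end{lemma}

\begin{proof}
An automorphic form is approximated by its constant term along $N^-$ as $z\to0$, with a rapidly decreasing error (\emph{cf.} \cite[\S I.2]{MW}). So the normalized integrand converges pointwise to $\phi^c\vartheta$, and we only need to dominate it.

Let $|z|\leq1$, and write $h=utg$ in a Siegel set. Here $u\in U_j(\A)$ and $g$ lie in compact sets, and $t\in\Gamma^j$ satisfies $|t_1|\geq\dots\geq|t_j|$ and $\det t=1$.

\emph{First bound.} By (T2) and induction on the rank, every theta function is $O(\delta^\eta)$ on a Siegel set. Let $d\in\Gamma^m$, and let $d^+$ be its decreasing rearrangement. We claim that
$$|\phi(g_1dg_2)|\ll\delta(d^+)^\eta$$
for $g_1,g_2$ in compact sets. Indeed, let $d'$ be the torus part of a Siegel representative of $g_1dg_2$. Then $|d'_{i+1}\cdots d'_m|$ is comparable to the height of $\mathbf v\,g_1dg_2$, for a non-zero rational vector $\mathbf v$ in an exterior power. It is therefore $\gg|d^+_{i+1}\cdots d^+_m|$. Since the determinants are comparable, $\delta(d')\ll\delta(d^+)$.

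For $d=\mathrm{diag}(zt,1)$ we have $\delta(d^+)=\delta(t)\prod_i\max(|zt_i|,|zt_i|^{-1})^k$. Hence, for a constant $C_1$,
\begin{equation}\label{eqboundone}
|\det z|^{k\eta}\,|\phi^-(zh)|\ll\delta(t)^\eta\max(1,|zt_1|)^{C_1}.
\end{equation}

\emph{Second bound.} Suppose that $T=|zt_1|\geq1$. Let $i$ be the first index below $j$ with $|zt_{i+1}|<T^{1-i/j}$, and put $i=j$ if there is none. Then every root in $N_i$ has absolute value at least $T^{1/j}$ on $\mathrm{diag}(zt,1)$.

The group $N_i$ is abelian. The function $(\phi^\sharp)^+$ has uniform moderate growth, and its constant term along $N_i$ vanishes. Fourier expansion along $N_i$ and integration by parts therefore show that it decreases rapidly in $T$. Using \eqref{eqexchange} and $|z|^{-1}\leq|t_1|$, we get
\begin{equation}\label{eqboundtwo}
|\det z|^{k\eta}\,|\phi^-(zh)|\ll_A|t_1|^{C_2}\,T^{-A}
\end{equation}
for every $A$, with $C_2$ independent of $A$.

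Given $\varepsilon>0$, use \eqref{eqboundone} when $|zt_1|\leq|t_1|^{\varepsilon/C_1}$, and \eqref{eqboundtwo} otherwise. The left-hand side is then $O(\delta(t)^\eta|t_1|^\varepsilon)$, uniformly in $z$. We have $|\vartheta(zh)|\ll\delta(t)^\eta$, and the measure on the Siegel set has density $\delta(t)^{-1}$. The resulting majorant $\delta(t)^{-1/m}|t_1|^\varepsilon$ is integrable for small $\varepsilon$.
\end{proof}

\subsection{Proof of Proposition \ref{propvanish}}

Choose a non-empty finite set $S'$ of places, disjoint from $S$, outside which $x$ is the class of the spherical vector. Write $x_{S'}=[e']$ with $e'\in\ol\Theta_{j,S'}$.

For $v\in S'$, choose $\xi_v\in\Theta_{m,v}$ with $E\xi_v$ in the Kirillov subspace. We take its Whittaker function on $\ol G_j$ to be supported on $\mu_nU_jK'_v$, for a small compact open subgroup $K'_v$ fixing $e'$. After scaling, $\zeta(E\xi_{S'},e')=x_{S'}$.

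Let $\xi_S\in\Theta_{m,S}$ and $\vartheta_S\in\ol\Theta_{j,S}$ be arbitrary. Let $\phi=\xi_S\otimes\xi_{S'}$ and $\vartheta=\vartheta_S\otimes e'$, completed by the spherical vectors at the other places.

By \eqref{eqexchange} and \eqref{eqfourier}, for fixed $z$ the integral on the left of Lemma \ref{lemasymp} is a multiple of
\begin{equation}\label{eqslice}
\int_{U_j(\A)\bs G_j(\A)^1}W_{\phi^\sharp}(zh)\,W_\vartheta(zh)\,dh.
\end{equation}
The unfolding is justified because $h\mapsto W_{\phi^\sharp}(zh)$ is rapidly decreasing on $U_j(\A)\bs G_j(\A)^1$.

Since $\J(\Theta_{m,v})$ is a line for $v\notin S$, the function $W_{\phi^\sharp}$ is a product over these places, times a function of $h_S$. In \eqref{eqslice}, fix $h_S$ and the valuations of $\det h_v$ for $v\notin S$, and integrate over the places outside $S$.
\begin{itemize}
\item The places in $S'$ give $x_{S'}$ or $0$.
\item By Proposition \ref{propBHzero}, each place outside $S\cup S'$ gives a scalar multiple of $[\bar\theta_j^0]$.
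\end{itemize}
The result is a multiple of $\ell_{zh_S\vartheta_S}(x)$, which is $0$ by hypothesis. So \eqref{eqslice} vanishes for every $z$. By Lemma \ref{lemasymp}, the Petersson product of $\phi^c$ and $\vartheta$ is zero.

The Petersson product and the constant term $c$ both factor over the places outside $S$. By Theorem \ref{thmlocal}(1) at the places in $S'$, this Petersson product is therefore a non-zero multiple of $\ell_\theta(Dx)$, where
$$\theta=\langle c(\xi_S),\vartheta_S\rangle\in\Theta_{k,S}.$$
As $\xi_S$ and $\vartheta_S$ vary, these vectors span a non-zero invariant subspace of $\Theta_{k,S}$. This subspace is dense, and $\theta\mapsto\ell_\theta(Dx)$ is continuous. Hence $\ell_\theta(Dx)=0$ for all $\theta$. This proves Proposition \ref{propvanish}, and with it Theorem \ref{thmmain}. \qed

\section{Calculation of Rankin--Selberg convolutions}

Let $\sigma$ be an irreducible anti-genuine automorphic representation of $\ol G_r(\A)$, and let $\varphi\in\sigma^{K^S}$. Let $\theta\in\Theta_k^{K^S}$, and let $\theta'\in\Theta_j^{K^S}$ correspond to it in Theorem \ref{thmmain}.

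Define a holomorphic section $f_s$ of $\ol\Theta_j\times\sigma\nu^{s-1/2}$ as follows. Outside $S$ it is the normalized spherical vector. At $S$ it is supported on $P^-N$, and $f_s(u)=\Phi(u)\,\ol{\theta'}\otimes\varphi$ for $u\in N(F_S)$, where $\Phi$ is a test function with $\int\Phi\psi=1$. For large $\Re s$, put
$$E(g,s)=\sum_{\gamma\in P^-(F)\bs G_{j+r}(F)}f_s(\gamma g),\qquad W_E(s)=\int_{U_{j+r}(F)\bs U_{j+r}(\A)}E(u,s)\,\psi(u)\,du.$$

\begin{theorem}\label{thmBH}
Put $\|\bl\|=\prod_vq_v^{|\lambda_v|}$. For large $\Re s$, we have
$$\sum_{\bl}\tau_\varphi(\bl)\,\tau_\theta(\bl)\,\|\bl\|^{-s}=L^S\big(ms-\tfrac{k-1}2,\sigma\times\rho\big)\,W_E(s),$$
where $\bl$ ranges over the families of partitions with at most $\min(r,k)$ rows, almost all zero.
\end{theorem}

\begin{proof}
Let $x_v$ be the spherical vector of $\sigma_v$, and define $\ell_\varphi$ as in Section \ref{secglobal}. The left-hand side is $\ell_\theta\otimes\ell_\varphi$ applied to the Dirichlet series $\bigotimes_{v\notin S}Z(\theta_k^0,x_v;s)$.

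Only the open Bruhat cell contributes to $W_E(s)$. By our choice of $\Phi$, the value $W_E(s)$ is $\ell_{\ol{\theta'}}\otimes\ell_\varphi$ applied to $\bigotimes_{v\notin S}J(\bar\theta_j^0,x_v;s-\frac12)$.

By the choice of $\theta'$ and Theorem \ref{thmlocal}(3), the forms $\ell_\theta\circ D$ and $\ell_{\ol{\theta'}}$ agree on a basis, so they are equal. Theorem \ref{thmlocal}(2) now gives the identity.
\end{proof}

\end{document}
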